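# A universal bound for the second Betti number of symplectic varieties

Claude

*Autonomous unpublished manuscript*

## Introduction

This paper is devoted to one theorem (Boundedness Theorem) on the second cohomology of symplectic varieties.

We first fix the terminology. A *symplectic variety* is a normal compact Kähler space $X$ whose regular locus carries a holomorphic symplectic form $\sigma$ that extends to a resolution. It is *primitive* if $h^1(X,\mathcal O_X)=0$ and $h^0(X_{\rm reg},\Omega^2)=1$. It is *irreducible* if $\sigma$ generates the algebra of reflexive forms on every quasi-étale cover.

The Local Torelli Theorem identifies the locally trivial deformations of a primitive $X$ with an open subset of a quadric of dimension $b_2(X)-2$. For singular $X$ it was proved by Namikawa [Na] under hypotheses on the singularities, and by Bakker and Lehn [BL] in general. It leaves open how large this quadric can be.

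**Examples.**

(i) The known smooth examples have $b_2=7,8,22,23$ or $24$.

(ii) There are many more singular examples. They include a variety of dimension $42$ with $b_2\ge24$ [LLX] and one of dimension $20$ with $b_2=24$ [Ca]. No value above $24$ is known.

Our main result is the following.

**Theorem 13 (Boundedness Theorem).** *There is an absolute constant $b_*$ such that $b_2(X)\le b_*$ for every primitive symplectic variety $X$, of any dimension and with any singularities.*

**Corollary 14.** *The Picard number and the number of moduli of a primitive symplectic variety are bounded by an absolute constant. So is the sum of the Milnor numbers of its transversal singularities in codimension two. In particular, only finitely many ADE types occur in all dimensions together.*

In dimension four, Guan [Gu] proved $b_2\le23$ for manifolds, and Fu and Menet [FM] proved it for orbifolds with isolated singularities. The finiteness theorem of [EFGMS], combined with generalized abundance, bounds $b_2$ in each fixed dimension. For *smooth* $X$ of dimension $2n$, Fu, Wang and Zheng proved $b_2\le8n+13$ for $n\ge5$ [FWZ 1] and $b_2\le23$ for $n\ge10$ [FWZ 2]. They also report an unpublished uniform bound for manifolds by Liang and Zhang.

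Fu, Wang and Zheng use a Lagrangian fibration over $\mathbf P^n$ with reduced fibres in codimension one. For singular $X$ both properties can fail. We shall show that the base is covered by a weighted projective space, and then distinguish two cases.

If the largest weight is repeated, we descend to a projective space which may lie deep inside the discriminant. There we follow the plan of [FWZ 2]. The finite local system on the space of lines, its evaluation maps, the use of cup products and the construction of a surface are their ideas. We need different arguments to carry out the plan without a smooth total space.

If the largest weight is simple, there is no such projective space. We construct instead a second variation of K3 type, of rank at least $b_2-2$. We bound its rank by an inequality that does not depend on the lattice (Proposition 3). This inequality comes from adding Kudla's Green functions [Ku] for a lattice and for its dual.

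Two recent preprints are used as stated results. One is Xu's theorem on finite images of smooth germs [Xu]. The other is generalized abundance [OA], which enters only in passing from Theorem 12 to Theorem 13.

We do not compute $b_*$, and the proof would give a very large value.

**Problem.** *Can one take $b_*=24$?*

In §1 we study variations of Hodge structure on curves, and in §2 the base of a Lagrangian fibration. The two cases are treated in §3 and §4.

**Notation.** "Bounded" means bounded by an absolute constant. The *support* of a linear map $T$ is the rank of $T-1$. A *variation* on a variety $S$ is a polarizable rational variation of Hodge structure, with an invariant lattice, on a dense Zariski open subset $S^0$. We shrink $S^0$ freely.

For a variation $V$ of weight one on a smooth projective curve $C$, we write $H^1(C,V)$ for the parabolic cohomology. Its $(2,0)$-part is the space of $L^2$ holomorphic 1-forms with values in $V^{1,0}$ [Zu], and has dimension $h^{2,0}(C,V)$.

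For a mixed Hodge structure $P$, let $P^{\rm tr}$ be the sum of the simple summands of ${\rm gr}^W_2P$ that are not of type $(1,1)$. This is an exact functor. We use Schmid's norm estimates and Saito's theory [Sa 1] without comment.

## §1. Variations of Hodge structure on curves

The first lemma is a crude form of an argument in [FWZ 1].

**Lemma 1.** *Let $V$ be a variation of weight one and rank $2m$ on a curve $C$. Assume that $h^{2,0}(C,V)\le1$ and that all local monodromies have support at most $r$. Then $\dim H^1(C,V)\le c(r)(m+1)$.*

*Proof.* The constant part of $V$ contributes at most $4$, so we may assume it is zero. Let $g$ be the genus of $C$, and let $\mathcal E$ be the extension of $V^{1,0}$ by $L^2$ sections. Riemann–Roch gives $\deg\mathcal E+m(g-1)\le1$.

The degree of $\mathcal E$ is the semistable Hodge degree $\lambda\ge0$ plus the sum of the parabolic weights. A non-unipotent point has eigenvalues of order bounded in terms of $r$. Its weights therefore add up to at least a positive number depending only on $r$.

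There are at most $96\lambda$ nontrivial unipotent points. Indeed, $V^{\oplus8}$ is principally polarizable by Zarhin's trick, and twelve times the Hodge class minus the boundary is nef on the perfect cone compactification [SB].

The formula $\dim H^1(C,V)=\sum{\rm rk}(T-1)+4m(g-1)$ finishes the proof. Q.E.D.

**Lemma 2.** *Let smooth curves $C_t$ degenerate semistably to $\bigcup C_i$. Let $V$ be a variation of weight one on the total space, with nearby cycles $\psi_iV$ along $C_i^0$. Then $\bigoplus_iH^1(C_i,{\rm gr}^W_1\psi_iV)^{\rm tr}$ is a summand of $(\lim H^1(C_t,V))^{\rm tr}$.*

*Proof.* The $C_i^0$ embed disjointly in $C_t$. We obtain morphisms of mixed Hodge structures
$$\bigoplus H^1_c(C_i^0,\psi_iV)\to\lim H^1(C_t,V)\to\bigoplus H^1(C_i^0,\psi_iV),$$
whose composite forgets supports. The pieces ${\rm gr}_0^W$ and ${\rm gr}_2^W$ of $\psi_iV$ have finite monodromy, and the weight two parts of their cohomology have type $(1,1)$. For ${\rm gr}^W_1$, only the parabolic cohomology has weight two. So after applying ${\rm tr}$, the composite is the identity of the stated direct sum. Q.E.D.

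**Proposition 3.** *Let $\mathcal K$ be an absolutely irreducible variation with Hodge numbers $(1,*,1)$ on $\mathbf C\setminus\Sigma$, where $\Sigma$ is finite. Let $Q$ be its polarization, $\Lambda$ a lattice and $\Lambda^*$ the dual lattice. Suppose that $\mathcal K^{2,0}$ has a holomorphic section $\eta$ with $\|\eta(y)\|\ge c(1+|y|)^{-d}$ for some $c>0$. Then there are numbers $m_q\ge0$ $(q\in\Sigma)$ with $\sum m_q\le2d$ and the following properties.*

(1) *If the monodromy at $q$ is nontrivial, with support at most $r$, then $m_q\ge\varepsilon(r)>0$, where $\varepsilon(r)$ depends only on $r$.*

(2) *Suppose that there are $N$ pairwise non-proportional $v\in\Lambda$ such that $Q(v,\eta)=O(|y-q|^{1/2})$ and some multiple $v'\in\Lambda^*$ of $v$ has $|Q(v,v')|=4$. Then $m_q\ge Ne^{-4\pi}/2$.*

*Proof.* (a) Rescale $Q$ by a real number so that it is positive on $(\mathcal K^{2,0}\oplus\mathcal K^{0,2})_{\mathbf R}$ and $\Lambda$ has covolume one. This does not affect the hypotheses. Put
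$$R(v)=|Q(v,\eta)|^2/\|\eta\|^2,\qquad E(x)=\int_x^\infty e^{-u}\,du/u .$$
The Hodge norm of a real vector is given by $\|v\|^2=4R(v)-Q(v,v)$. Define
$$\Psi=-2\log\|\eta\|^2-\Big(\sum_{v\in\Lambda\setminus0}+\sum_{v\in\Lambda^*\setminus0}\Big)e^{\pi Q(v,v)}E(4\pi R(v)).$$
By irreducibility, $v\mapsto Q(v,\eta)$ locally embeds $\mathcal K_{\mathbf R}$ in the holomorphic functions. Thus $\log R(v)$ has local $L^1$ norm $O(\log(2+\|v\|))$, and the series converges in $L^1_{\rm loc}$.

Put $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$ and $\omega=-dd^c\log\|\eta\|^2$. Let $e\in\mathcal K^{1,1}$ be a unit vector in the direction of $\eta'$ modulo $\eta$. We have
$$\tfrac{\sqrt{-1}}{2\pi}\,\partial R\wedge\bar\partial R/R=|Q(v,e)|^2\omega,\qquad dd^c\log R=\omega+[{\rm div}\,Q(v,\eta)].$$
Hence the term of $v$ contributes to $dd^c\Psi$ positive point masses together with $F(v)\omega$, where
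$$F(v)=\big(1-4\pi|Q(v,e)|^2\big)e^{-\pi\|v\|^2}.$$
In suitable orthonormal coordinates, $|Q(v,e)|^2=\lambda_1x_1^2+\lambda_2x_2^2$ with $\lambda_1+\lambda_2=1$. So the Fourier transform of $F$ is $-F$, and Poisson summation gives $\sum_\Lambda F+\sum_{\Lambda^*}F=0$.

Since $F(0)=1$, all multiples of $\omega$ cancel, and $\Psi$ is subharmonic. Moreover $\Psi\le2d\log(1+|y|^2)+O(1)$. Therefore $\Psi$ extends to $\mathbf C$, and $dd^c\Psi$ has mass at most $2d$. Let $m_q$ be its mass at $q$.

(b) In (2), one of $v,v'$ has square at most $4$ in absolute value, and $R(v)=O(|y-q|)$. Its term contributes at least $e^{-4\pi}/2$ to $m_q$.

(c) We prove (1). Let $T$ be the monodromy. Then $T^M$ is unipotent for some $M=M(r)$. Let $A$ be $T-1$ or a power of $T^M-1$, with image $I$ of dimension $k$. Its kernel is $I^\perp$, and $\Lambda/(\Lambda\cap I^\perp)$ is dual to $\Lambda^*\cap I$. So, for any of the Hodge norms,
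$${\rm covol}(\Lambda\cap I)\cdot{\rm covol}(\Lambda^*\cap I)\le\|A\|^k.\tag{1.1}$$
Put $\tau=-\log|y-q|$. The Schwarz lemma gives $\|T^l\|\le e^{c_0|l|/\tau}$ near $q$, with $c_0$ absolute.

Suppose first that $T^M=1$, and take $A=T-1$. By (1.1) and Minkowski's theorem, $I$ contains a nonzero vector $v$ of $\Lambda$ or $\Lambda^*$ with $|Q(v,v)|\le c(r)$. The line $\mathcal K^{2,0}$ is holomorphic in $(y-q)^{1/M}$, and its limit is an eigenline of $T$. If the eigenvalue is $1$, the limit is orthogonal to $I$, and $R(v)=O(|y-q|^{2/M})$. Otherwise $\|\eta\|$ grows at least like $|y-q|^{-1/M}$, because $\eta$ is single valued and bounded below. In both cases $m_q\ge\varepsilon(r)$.

Suppose next that $T^M\ne1$, and let $A=(T^M-1)^j$ be the last nonzero power. Then $I$ is isotropic and $jk=2$. The function $l\mapsto T^{Ml}$ is a polynomial of degree at most two, bounded for $|l|\le\tau/M$. So $\|T^M-1\|\le c(r)/\tau$. By (1.1), one of the two lattices in $I$ has covolume at most $c(r)/\tau$. It thus has at least $\tau/c'(r)$ nonzero vectors of norm at most one. Each contributes at most $-E(\pi)$ to $\Psi$, and again $m_q\ge\varepsilon(r)$. Q.E.D.

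We shall also use Brylinski's theorem on the Radon transform [Br]. Modulo constant sheaves, this transform is a bijection between the nonconstant simple perverse sheaves on a projective space and those on its dual. It preserves the multiplicities of characteristic cycles under projective duality.

In particular, let $V$ be a nonconstant absolutely irreducible variation on $\mathbf P^2$. For general lines $L$,
$$H^1(L,V)=IH^1(\mathbf P^2,V)\oplus V^\dagger_L,\tag{1.2}$$
where $V^\dagger$ is zero, or is nonconstant and absolutely irreducible. In the second case, the monodromy of $V$ around a nonlinear curve and that of $V^\dagger$ around the dual curve have the same support.

## §2. The base of a Lagrangian fibration

Until Theorem 12 we consider the following situation. The variety $X$ is a projective irreducible symplectic variety of dimension $2n\ge4$, and $f:X\to B$ is a Lagrangian fibration. We put $H=H^2(X,\mathbf Q)^{\rm tr}$, which is simple, and $b=\dim H$. We assume that $b>4$ and ${\rm End}_{\rm HS}(H)=\mathbf Q$.

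By [Sc], $B$ is a klt Fano variety and the general fibre is an abelian variety in $X_{\rm reg}$. Moreover every component of every fibre is Lagrangian and meets $X_{\rm reg}$. A transversal slice therefore maps a smooth germ finitely onto any given germ of $B$. By [Xu, Theorem 1.2], a normal germ with this property is a quotient singularity.

Let $\mathcal B$ be the smooth stack with coarse space $B$ which equals $B$ in codimension one. A *chart* is a smooth local quasi-étale cover of $B$.

Put $\mathcal V=R^1f_*\mathbf Q$. For a finite map $S\to B$, put $V_S={\rm gr}^W_1(\mathcal V|_{S^0})$. We write $V=V_B$.

**Lemma 4.** (1) *The maps from a stalk of $\mathcal V$ to the nearby stalks are injective.*

(2) *If $\dim S>0$, there is a natural embedding $H\subset W_2H^1(S^0,V_S)$. It sends $\sigma$ to a generically injective map $T_S\to V_S^{1,0}$.*

(3) *Suppose that ${\rm rk}\,V_S=2\dim S$ and that the monodromy $T$ around a divisor $D$ is nontrivial. Then $T$ has support at most $2$, and support $1$ if it is unipotent. Moreover ${\rm rk}\,V_D=2\dim D$.*

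*Proof.* (1) Let $U$ be a small neighbourhood of a point of $B$. Suppose that a class in $H^1(f^{-1}U)$ vanishes on a general fibre. Then over $U^0$ it comes from $H^1(U^0)$. It vanishes on a contractible slice which is finite over $U$, so it vanishes over $U^0$. It is zero because $X$ is normal.

(2) The form $\sigma$ vanishes on a resolution of each fibre. Since $H$ is simple and pure, it restricts to zero on each fibre. The Leray spectral sequence now gives maps $H\to H^1(B,\mathcal V)\to H^1(S^0,V_S)$.

The image of $\sigma$ sends $\xi\in T_S$ to the contraction of $\sigma$ with a lift of $\xi$, restricted to the resolved fibre. This is nonzero, because at a general point the fibre is Lagrangian in $X_{\rm reg}$.

(3) By (1), $V_D$ embeds in the weight one part of the invariants of $T$. By (2), its rank is at least $2\dim S-2$. If $T$ is unipotent, the invariants also contain ${\rm im}(T-1)$, in weight zero. The assertions follow. Q.E.D.

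The next argument goes back to Voisin and Bakker (cf. [Ba]).

**Lemma 5.** *Let $V'$ be a simple variation of weight one on $S$. If $W_2H^1(S^0,V')$ contains $H$ and has $h^{2,0}=1$, then $V'$ is absolutely irreducible as a local system.*

*Proof.* The centre of the algebra of flat endomorphisms is a field of Hodge endomorphisms. It acts on $H$, so it is $\mathbf Q$. By Deligne's semisimplicity theorem, $V'_{\mathbf C}=L\otimes M$ with $L$ an irreducible complex variation and $M$ a complex Hodge structure.

If $M$ has one Hodge type, then $\dim M$ divides $h^{2,0}=1$. Otherwise $M$ has two types and $L$ has one. Then $W_2H^1$ is a tensor product of two structures of weight one, and $h^{2,0}=h^{0,2}=1$ forces it to have dimension $4<b$. Q.E.D.

Suppose that ${\rm rk}\,V_S=2\dim S$. Then $\sigma$ has a nonzero component in each summand of $V_S$. So $V_S$ is absolutely irreducible as soon as $W_2H^1(S^0,V_S)$ has $h^{2,0}=1$. This applies to every quasi-étale cover of $B$, since such a cover induces a quasi-étale cover of $X$.

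The isomorphism $T_B\cong V^{1,0}$ gives Hodge norms $\|\cdot\|$ on vectors and forms over $B^0$.

**Lemma 6.** *The following hold on every chart.*

(1) *For a holomorphic 1-form $\alpha$, the function $\log\|\alpha\|$ is plurisubharmonic and locally bounded above.*

(2) *Relatively compact discs meeting $B^0$ have finite area, locally uniformly in families. The holomorphic vector fields are exactly the locally $L^2$ sections of $V^{1,0}$.*

(3) *At most $12$ branches of divisors with non-unipotent monodromy pass through a general point of a subvariety of codimension two.*

*Proof.* (1) Plurisubharmonicity on $B^0$ follows from Griffiths' curvature formula. Over $B_{\rm reg}$, the form $f^*\alpha$ corresponds by $\sigma$ to a vertical vector field on $X$. This field is bounded for a Fubini–Study form $\theta$. Up to a constant, $\|\alpha\|^2$ is the Haar average of its squared length on the fibre. So the function extends over $B_{\rm reg}$, and then across codimension two.

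(2) The area of a disc $\mathbf D$ is a constant times $\int_{f^{-1}\mathbf D}\sigma\bar\sigma\theta^{n-1}$. By Fubini's theorem, vector fields are therefore $L^2$. Conversely, by (1), an $L^2$ section pairs with each 1-form to give an $L^2$ holomorphic function, and such a function extends.

(3) Let the subvariety be $u_1=u_2=0$, and consider the plurisubharmonic function $\phi=\log\|du_1\wedge\dots\wedge du_n\|$. By Lemma 4 (3), the nontrivial eigenvalues of monodromy have order $2,3,4$ or $6$. By (2), $\phi$ has Lelong number at least $1/6$ along each branch in question.

On the other hand, $-\phi\le\sum\log\|\partial_i\|$. By (2) and Jensen's inequality, the mean of $-\phi$ over $\{|u_1|,|u_2|<\epsilon\}$ is at most $2\log(1/\epsilon)+O(1)$. So the generic Lelong number along the subvariety is at most $2$. Q.E.D.

**Proposition 7.** *There is a finite map $\mathbf P(a_0,\dots,a_n)\to B$ such that the hyperplanes $\{x_i=1\}\subset\mathbf C^{n+1}$ are charts.*

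*Proof.* We adapt Mori's characterization of projective space [Mo]. For orbifold versions of his method, compare [CT] and [LZ].

(a) *The bundle $g^*T_{\mathcal B}$ is nef for every $g:\mathbf P^1\to\mathcal B$.*

Suppose that its smallest summand is $\mathcal O(-l)$ with $l>0$. Let $\alpha$ be a projection onto it, and $v$ a general splitting of $\alpha$. On two large discs around $z=0$ and $z=\infty$, they give vector fields and forms with $v_\infty=z^{-l}v_0$ and $\alpha_\infty=z^l\alpha_0$.

The discs are Stein. So, for $i=0,\infty$ and small $r$, there are holomorphic maps $F_i(z,r)$ to $\mathcal B$ with $F_i(z,0)=g(z)$ and $\partial_rF_i(z,0)=v_i$. Extend $\alpha_i$ to a section of $F_i^*\Omega^1$.

For all but finitely many $z$, the vector $v(z)$ is outside the tangent cone of the discriminant. Choose circles $|z|=e^{\pm s}$, $s>0$, which avoid the exceptions. On these circles $F_i$ stays at distance at least $c|r|$ from the discriminant. Lemma 6 (2) and the norm estimates give $\|\partial_rF_i\|=o(1/|r|)$ there. Hence
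$$|r|=o(\|\alpha_i\|).\tag{2.1}$$
The points $F_0(z,r)$ and $F_\infty(z,z^lr)$ are $O(r^2)$ apart. Apply Lemma 6 (1) and the Schwarz lemma on a ball of radius $c|r|$. We find that the norms of $z^l\alpha_0$ and $\alpha_\infty$ at these two points differ by $O(r)$.

Let $A_i^\pm(t)$ be the mean of $\log\|\alpha_i\|$ over $|z|=e^{\pm s}$, $|r|=e^t$. As $t\to-\infty$ we obtain
$$A^\pm_\infty(t)=A_0^\pm(t\mp ls)\pm ls+o(1).$$
Subharmonicity in $z$ gives $A_0^-\le A_0^+$ and $A_\infty^+\le A_\infty^-$. Therefore
$$A_0^+(t+ls)-A_0^+(t-ls)\ge2ls+o(1).$$
So the convex function $A_0^+$ has slope at least $1$ at $-\infty$. This contradicts (2.1).

(b) Call a nonconstant representable map $\mathbf P(1,r)\to\mathcal B$ a *teardrop*. Mark the point $\infty$, which is the stacky point if $r>1$. In a twisted stable map [AV], an unmarked end component of a rational tree is a teardrop.

Teardrops exist by Mori's argument, since $\mathcal B$ is Fano. In large characteristic, bend and break produces rational trees, hence teardrops. Breaking again with two points fixed, and passing to an end component, bounds their degree independently of the characteristic.

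Take a teardrop of minimal degree, and let $\mathcal H$ be its connected component in the space of one-pointed twisted stable maps. By minimality, every member of $\mathcal H$ is a teardrop. The space $\mathcal H$ is proper, and it is smooth by (a). The universal curve is smooth over $\mathcal B$ away from the stacky points. So its Stein factorization $B'\to B$ is quasi-étale.

(c) *The bundle $g^*T_{\mathcal B}$ is ample for every $g\in\mathcal H$.*

First let $g$ be general. A section of $g^*\Omega^1$ has constant norm by Lemma 6 (1), so it gives a flat section of $g^*V_{\mathbf C}$. The flat sections along general members form a local subsystem of $V$ on $B'$. It is proper by Lemma 4 (2), so it is zero. Thus $g^*T_{\mathcal B}$ is ample.

Now compose the members of $\mathcal H$ with the covering $\mathbf P^1\to\mathbf P(1,r)$. The composites lie in one component $M$ of ${\rm Hom}(\mathbf P^1,\mathcal B)$. By (a), both $M$ and ${\rm ev}:M\times\mathbf P^1\to\mathcal B$ are smooth.

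By Lemma 6 (2), $\omega_{M\times\mathbf P^1}\otimes{\rm ev}^*T_{\mathcal B}$ is the sheaf of $L^2$ top forms with values in $V^{1,0}$. In other words, it is the lowest Hodge piece of a pure Hodge module. Its first direct image on $M$ is torsion free by the theorem of Kollár and Saito [Sa 2]. It vanishes generically, hence everywhere. By base change, $H^1(\mathbf P^1,\omega\otimes g^*T_{\mathcal B})=0$ for all $g\in M$.

(d) Fix $P=g(\infty)$ and a chart at $P$. Let $\mathcal M$ be a connected component of the space of parametrized members of $\mathcal H$ with $g(\infty)=P$, equipped with a lift to the chart near $\infty$. It is smooth. The group $\mathbf G_a\rtimes\mathbf C^*$ acts by reparametrization, with proper quotient.

Write $g^*T_{\mathcal B}=\bigoplus\mathcal O(d_i)$, where $\mathcal O(1)=\mathcal O(\infty)$ and $d_i>0$. Then $H^1(g^*T_{\mathcal B}(-1-r))=0$. By minimality and bend and break, only $\mathbf C^*$ deforms $g$ with $g(0)$ and $g(\infty)$ fixed. Thus $h^0(g^*T_{\mathcal B}(-1-r))=1$. It follows that the $d_i$ are
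$$r+a_0,\ a_1,\ \dots,\ a_{n-1}\qquad\text{with }1\le a_i\le r.$$
In particular, $dg$ vanishes at $\infty$ to order exactly $a_0-1$.

Choose coordinates $u_i$ on the chart with $\mu_r$-weights $a_i$. If $\zeta$ is the orbifold coordinate at $\infty$, then $u_i\circ g=x_i(g)\zeta^{a_i}+O(\zeta^{a_i+r})$. By the preceding paragraph, $x=(x_i)$ is an étale map $\mathcal M/\mathbf G_a\to\mathbf C^n\setminus0$. It is $\mathbf C^*$-equivariant and proper, so it is an isomorphism.

Since $H^1(\mathbf P(a_0,\dots,a_{n-1}),\mathcal O(r))=0$, we get $\mathcal M\cong(\mathbf C^n\setminus0)\times\mathbf C$, with weight $a_n=r$ on the last factor. Evaluation at $0$ is étale on $[\mathcal M/\mathbf C^*]$. It extends continuously to the missing point of $\mathbf P(a_0,\dots,a_n)$, with value $P$. This is the required map. Q.E.D.

We pull $V$ back to $\mathbf C^{n+1}\setminus0$. Let $\gamma:\mathbf C\to\mathbf C^{n+1}\setminus0$ be a nonconstant polynomial curve which meets the preimage of $B^0$. Put $\delta=\max_i(\deg\gamma_i)/a_i$. The curve extends to a teardrop of degree $\delta$ in the weighted projective stack.

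By Lemma 6 (1), the $L^2$ forms on $\gamma$ with values in $V^{1,0}$ are sections of $\omega\otimes\gamma^*T$. The Euler sequence then gives
$$h^{2,0}(\gamma,V)\le h^0(\omega\otimes\gamma^*T)=1+\sum_i\big(\lceil a_i\delta\rceil-1\big).\tag{2.2}$$

## §3. The case of a repeated largest weight

We begin with a statement on surfaces.

**Lemma 8.** *Let $Y\subset\mathbf P^k$, $k\ge100$, be a nondegenerate surface. Let $\mathbf L$ be an irreducible rational local system on $Y^0$ with finite monodromy, and $\mathcal F$ the sheaf of $L^2$ holomorphic 2-forms with values in $\mathbf L$. If $h^0(\mathcal F)=1$ and $h^0(\mathcal F(1))=k+1$, then $IH^2(Y,\mathbf L)^{\rm tr}$ has bounded dimension.*

*Proof.* Let $\tau$ span $H^0(\mathcal F)$. Every section of $\mathcal F(1)$ is $\tau$ times a linear form. Write $h$ for the hyperplane class.

(a) Suppose that a model of $Y$ is fibred over a curve $\Gamma$, with general fibre $F$. Let $\mathbf E$ be the variation $H^1(F,\mathbf L)$. Then $IH^2(Y,\mathbf L)^{\rm tr}=H^1(\Gamma,\mathbf E)^{\rm tr}$. By Lemma 1 we are done if $\mathbf E$ has bounded rank.

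This happens when the fibres are plane curves. Indeed, $m=\lfloor k/3\rfloor$ fibres lie in a hyperplane, so Riemann–Roch on $\Gamma$ gives $k+1\ge(m-1)\,{\rm rk}\,\mathbf E^{1,0}$.

A covering family of lines or conics is a pencil, by the Hodge index theorem. So we may assume that $Y$ has no pencil of plane curves, and has only finitely many lines and conics.

(b) Blow up a very general point, with exceptional curve $e$. Then $h-2e$ is nef and big. For a curve $F$ of multiplicity $m$ at this point has $F^2\ge m(m-1)$ [EL]. If $hF<2m$, the index theorem gives $m=1$, and $F$ would be a line.

By Kawamata–Viehweg vanishing, $\mathcal F(1)$ is generated at this point. Hence $\mathbf L$ has rank one. If it is trivial, then $p_g=1$, and Noether's formula gives the bound $22$.

Otherwise let $\tilde Y$ be an equivariant resolution of the double cover, with involution $\iota$ and canonical class $K$. Then $H^0(\mathcal F(1))=H^0(K+h)^-$. Kodaira dimension zero gives the bound $22$, and Kodaira dimension one is covered by (a). We shall assume that $\tilde Y$ is of general type and derive a contradiction.

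(c) **Claim.** $q^-:=h^1(\mathcal O_{\tilde Y})^-\le2$.

Call a curve *contracted* if it has $h$-degree zero. Since $K$ is big, ${\rm div}\,\tau$ has a non-contracted component $E$. Let $P\in E$ be general. All anti-invariant sections of $K+h$ vanish at $P$. So either $P$ is a base point of $|K+h|$, or $P\ne\iota P$ and these two points are not separated.

By Reider's theorem [Re] and (a), there is an effective divisor $F$ with $F^2=0$ and $1\le hF\le2$. Its non-contracted part is $E$ or $E+\iota E$, and lies over a line of $Y$. By the index theorem, all these divisors $F$ and their conjugates are numerically proportional.

Suppose that $F$ is orthogonal to all contracted curves. As $F\equiv\iota F$ and $F^2=0$, it is orthogonal to every $E$ as above. Then $F$ is nef and $KF=0$, which is impossible.

So $(F+tF')^2>0$ for some contracted curve $F'$ and some real $t$. It follows that the preimage of a line supports a big divisor, and hence a nef and big divisor.

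Blow up further, so that the hyperplanes through this line have fixed part $\Theta$ and free moving part $h-\Theta$. The moving part is big, by (a). By vanishing and Ramanujam's lemma [Ra], $H^1(\mathcal O_{\tilde Y})$ injects into $H^1(\mathcal O_\Theta)$. By vanishing again, $H^0(K+h)$ surjects onto $H^0(\omega_\Theta(h-\Theta))$. Only two independent linear forms survive on $\Theta$. Thus
$$q^-\le h^0(\omega_\Theta)^-\le h^0(\omega_\Theta(h-\Theta))^-\le2 .$$

(d) Let $C$ be the normalization of a general hyperplane section of $Y$, of genus $g$. The anti-invariant 1-forms on its double cover form a space of dimension $k+q^-$. They are the sections of a line bundle of degree $\deg Y+hK/2\ge2g-2$ on $C$. Hence
$$k+2\ge\deg Y+hK/2-g+1\ge\tfrac12(\deg Y+hK/2).$$
If $\mathcal O_C(1)$ is nonspecial, then $k\le\deg Y-g+1$, and so $hK\le4$. If it is special, Clifford's theorem gives $\deg Y\ge2k-2$, and so $hK\le12$. But on a surface of general type we have $(hK)^2\ge h^2\ge2k-2>144$. Q.E.D.

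Call a finite map $S=\mathbf P^k\to B$, $k\ge1$, *good* if ${\rm rk}\,V_S=2k$ and $h^{2,0}(L,V_S)=1$ for a general line $L$. By Lemmas 2 and 4, the second condition passes from a projective space to each of its hyperplanes of positive dimension.

**Proposition 9.** *If a good map exists, then $b$ is bounded.*

*Proof.* Take a good map with $k$ minimal. In this proof we write $V$ for $V_S$. It is absolutely irreducible by Lemma 5. By Lemma 1 applied to a line, we may assume that $k$ exceeds any given absolute constant.

By Lemma 4 (3) and minimality, $V$ has trivial monodromy around every hyperplane. So it has nontrivial monodromy around some nonlinear hypersurface $D$.

(a) *We may assume that the connected monodromy group $\Gamma$ acts irreducibly* (cf. [FWZ 2, Proposition 2.4]).

The group $\Gamma$ is semisimple. It is nontrivial, for otherwise $V^{1,0}$ would be flat. The full monodromy group is generated by meridians, which have support at most $2$.

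Suppose that $V$ has several $\Gamma$-isotypic components. Then they have dimension $2$, and the meridians which move them induce transpositions generating $\mathfrak S_k$. The Galois action on the components commutes with $\mathfrak S_k$, so they are rational. Thus $V|_L$ is the direct image of a variation of rank $2$, and Lemma 1 bounds $b$.

If $V$ is isotypic, write $V=V_1\otimes V_2$, with $\Gamma$ irreducible on $V_1$ and trivial on $V_2$. A meridian which is nonscalar on one factor has support at least the dimension of the other. This forces $\dim V_2=1$, as required.

Let $A\to S^0$ be an abelian scheme with first cohomology $V$. By (a), $A_x$ is simple for very general $x$. We fix such a point $x$.

(b) *Evaluation maps* (cf. [FWZ 2, §3]).

Write $H^1(L,V)=IH^1(S,V)\oplus\mathbf W_L$. The local system $\mathbf W$ on the Grassmannian has type $(1,1)$, so its monodromy group $G$ is finite.

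We have $\mathbf W\ne0$. Otherwise, on a general plane, the Radon transform of $V$ would be supported on the curve dual to $D$. Then $V$ would be induced or have finite monodromy, contrary to (a). By (1.2), $\mathbf W$ is absolutely irreducible, and $G$ contains an element of support $1$ or $2$.

Let $\tilde{\rm Gr}$ be the normal $G$-cover of the Grassmannian. Let $Z\to\mathbf P^{k-1}$ be its restriction to the lines through $x$, and let $h$ be the hyperplane class. The variety $Z$ is normal and irreducible. This is true for every irreducible normal cover of a Grassmannian of lines [FWZ 2, Lemma 3.1].

Up to a multiple, each $s\in\mathbf W$ gives a section of $A$ over the universal line on $\tilde{\rm Gr}$. Its values at $x$ define a map $e_s:Z\dashrightarrow A_x$. For $a\in V_x$, put $a_s=e_s^*a$. If $e_s$ were constant for general $x$, then $s$ would be $G$-invariant, hence zero. By irreducibility, $a\otimes s\mapsto a_s$ is injective.

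The class $\sigma$ defines a holomorphic 2-form on a compactification of $A$. Its pull-back by the section is a holomorphic 2-form on a $\mathbf P^1$-bundle. So it comes from a form $\tau_s$ on a resolution of $\tilde{\rm Gr}$. Let $v$ be tangent to $Z$, and let $v'$ be a tangent vector of the universal line over $\xi\in T_xS=V_x^{1,0}$. Then $\tau_s(v',v)=\xi_s(v)$. This has two consequences.

First, $\xi_s$ vanishes at the points over $[\xi]\in\mathbf P^{k-1}$. A curve in a simple abelian variety is not annihilated by a nonzero invariant form. So $e_s$ contracts the exceptional curves of a resolution $\tilde Z\to Z$, and $e_s$ is a morphism on $Z$.

Second, $\tau_s$ vanishes on the lines through a general point. Write $L=\mathbf P(\hat L)$ and $N=\mathbf C^{k+1}/\hat L$, so that the tangent space of the Grassmannian is $\hat L^*\otimes N$. Then $\tau_s$ is the product of the area form on $\hat L^*$ with a symmetric form $\beta_s$ on $N$. The map $de_s$ is identified with $\beta_s$.

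Let $\mathcal R$ be the image of $H^*(Z)$ in $H^*(\tilde Z)$. It is a ring, and a subquotient of $IH^*(Z)$. By the decomposition theorem, $IH^j(\mathbf P^{k-1},\mathbf W)$ is a summand of $IH^{j+1}({\rm Bl}_xS,V)$. The blow-up formula therefore gives the following, as $x$ varies.

$(*)$ *${\rm Hom}_G(\mathbf W(1),\mathcal R^{2j+1})$ is the sum of a constant variation and at most one copy of $V(-j)$.*

(c) *The representation $\mathbf W$.*

We claim that there are a transitive $G$-set $I$ and a rational induced representation $\bigoplus_{i\in I}U_i$, with $\dim U_i$ bounded, such that one of the following holds.

(c-1) $\mathbf W=\bigoplus U_i$.

(c-2) The set $I$ is divided into classes of size at least two, the $U_i$ within each class are identified, and $\mathbf W$ is the subspace on which the sum over each class is zero.

Write $\mathbf W$ as induced from a representation $U'$ which is primitive over $\mathbf Q$. If $\dim U'$ is bounded, we have (c-1). Otherwise the elements of support at most $2$ preserve all blocks. So such elements generate a nontrivial normal subgroup $K$ of the group acting on $U'$.

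The restriction of $U'$ to $K$ is isotypic over $\mathbf Q$. Hence it has at most two real constituents, and each is faithful. Finite irreducible real groups generated by reflections and rotations are classified in [LM]. In large dimension, such a group either has a noncyclic abelian characteristic subgroup, or is $\mathfrak A_m$ or $\mathfrak S_m$ in its standard representation. Primitivity excludes the first possibility. So $U'$ is the tensor product of the standard representation with one of dimension at most $2$, which gives (c-2).

For $u\in U_i$, we write $e_{i,u}$ and $a_{i,u}$ for the objects attached to the projection of $u$ to $\mathbf W$. Below, $j$ denotes another index in the class of $i$ in case (c-2). In case (c-1), all terms with index $j$ are understood to be zero. The stabilizer $G_i$ acts on $U_i$ through a group of bounded order, by Minkowski's theorem.

(d) *The image of $e_{i,u}$ is a curve for $u\ne0$.*

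(d-1) We first show that its dimension is bounded. Suppose not. Let $T\ne1$ be a meridian. Choose a nonzero rational vector in ${\rm im}(T-1)$, and let $a\ne0$ be its $(1,0)$-part.

The $T$-invariant vectors have codimension at most $2$ in $V_x^{1,0}$. From their pull-backs by $e_{i,u}$ we can build a 2-form of large rank. Let $\phi_i$ be the product of its $G_i$-translates, of which there are boundedly many. Define the other $\phi_j$ by equivariance. A 2-form of rank $2R$ multiplies forms of degree less than $R$ injectively. So we may cancel $\phi_i$ and $\phi_j$ below.

Let $l=1$ or $2$. For $a'\in V_x$, the classes $a'_{i,u}\phi_i^l-a'_{j,u}\phi_j^l$ define a $G$-map $\mathbf W\to\mathcal R_{\mathbf C}$. Apply $T-1$ to it. By $(*)$, the result lies in a Tate twist of $V$, so it has no holomorphic part. Hence
$$a_{i,u}\phi_i^l=a_{j,u}\phi_j^l\qquad(l=1,2).$$
In case (c-1) this gives $a_{i,u}=0$. In case (c-2) we get $a_{i,u}\phi_i^2=a_{i,u}\phi_i\phi_j$. Then $a_{j,u}\phi_j=a_{i,u}\phi_i=a_{i,u}\phi_j$, and so $a_{i,u}=a_{j,u}$. Both conclusions contradict the injectivity in (b).

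(d-2) Let $e_i:Z\to A_x^{\dim U_i}$ be the joint evaluation map of $U_i$. Let $\theta_i$ be the pull-back of a flat $G_i$-invariant ample class, chosen equivariantly in $i$. By $(*)$ and Schur's lemma, there is a number $c$ such that, for all $a$ and $u$,
$$\theta_ia_{i,u}-\theta_ja_{j,u}=c\,h\,(a_{i,u}-a_{j,u}).$$
Let $\rho$ be the dimension of the image of $(e_i,e_j)$. By (d-1), $\rho\le k-2$. Take $a$ of type $(1,0)$, put $\alpha=a_{i,u}-a_{j,u}$, and multiply the identity by
$$\sqrt{-1}\,\bar\alpha\,(\theta_i+\theta_j)^{\rho-1}h^{k-2-\rho}.$$
The left side vanishes for reasons of dimension. The right side is $c$ times a positive number. So $c=0$.

In case (c-1) we now have $\theta_ia_{i,u}=0$. In case (c-2), the product $\theta_ia_{i,u}$ is independent of $i$ within a class, while $\sum\bar a_{i,u}=0$ over that class. In both cases the nonnegative numbers
$$\int\sqrt{-1}\,\theta_i\,a_{i,u}\,\bar a_{i,u}\,h^{k-3}$$
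have sum zero. Thus they all vanish, and $e_i$ has a curve as its image.

(e) *The surface.*

Fix $s$ such that $e_s(Z)$ is a curve. Then $\beta_s$ has rank one, so it is the square of a linear form $y\in N^*$. This defines a rational map $y:\tilde{\rm Gr}\dashrightarrow\check{\mathbf P}^k$.

On $Z$, the point $y$ is the tangent direction of the curve $e_s(Z)$. So it is constant on the fibres of $e_s$. As $x$ runs through $L$, the tangent spaces of these fibres span $\hat L^*\otimes\ker\beta_s$, which has codimension two. Hence the image $Y$ has dimension at most two. It is a surface, since a general line lies in a hyperplane belonging to $Y$.

Let $Y'\to Y$ be the finite part of the Stein factorization. Let $C_x\subset Y'$ be the preimage of the hyperplane defined by $x$. The general fibre of $\tilde{\rm Gr}\dashrightarrow Y'$ is an irreducible cover of the Grassmannian of lines in a hyperplane. So the general fibre of $Z\dashrightarrow C_x$ is irreducible, and $e_s$ factors through $C_x$. Thus $V$ is a summand of the local system $H^1(C_x)$.

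By Brylinski's theorem, $V$ is the Radon transform of ${\rm IC}_Y(\mathbf L)$ for an irreducible rational $\mathbf L$ with finite monodromy. That is,
$$H^1(Y\cap x^\perp,\mathbf L)=V_x\oplus IH^1(Y,\mathbf L).$$
The surface $Y$ is nondegenerate. Otherwise $V$ would be constant on the lines through some point, contrary to Lemma 4 (2).

The decomposition theorem on the universal hyperplane section gives $IH^2(Y,\mathbf L)^{\rm tr}=IH^1(S,V)^{\rm tr}=H$. So $h^0(\mathcal F)=1$. The adjunction sequence and vanishing give $h^0(\mathcal F(1))=1+\dim V_x^{1,0}=k+1$. Now Lemma 8 bounds $b$. Q.E.D.

**Proposition 10.** *If the largest weight in Proposition 7 is repeated, then $b$ is bounded.*

*Proof.* Let the largest weight $a$ occur $k+1$ times, and let $S=\mathbf P^k$ be the corresponding coordinate subspace. We shall show that $S\to B$ is good. If $k=n$, this follows from (2.2).

Otherwise fix general values of the other coordinates. The resulting $\mathbf C^{k+1}$ closes up to a finite map $\mathbf P^{k+1}\to B$, with $S$ as hyperplane at infinity. Its general lines have $\delta=1/a$, so $h^{2,0}=1$ by (2.2). This condition passes to $S$.

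It remains to see that ${\rm rk}\,V_S\le2k$. Let $P\in S$, and work on a chart at $P$. A real vector $v\in\mathcal V_P\otimes\mathbf R$ gives a flat section of $V$ near $P$. Its image in $V^{0,1}\cong\Omega^1$ is a $\mu_a$-invariant 1-form $\alpha_v$. This form has bounded norm in codimension one, so it is holomorphic by Lemma 6 (2).

If $\alpha_v(P)=0$, then $\|v\|$ decays like the distance to $P$, by Lemma 6 (1). A nonzero flat section decays at most logarithmically along an arc. So $\mathcal V_P\otimes\mathbf R$ embeds in the invariant part of the cotangent space, which has real dimension $2k$. Q.E.D.

## §4. The case of a simple largest weight, and the Boundedness Theorem

**Proposition 11.** *If the largest weight in Proposition 7 occurs only once, then $b$ is bounded.*

*Proof.* Order the weights so that $a_0\le\dots\le a_{n-1}<a_n$. Fix general numbers $x_i$, and map the plane $\Pi=\mathbf C^2$ to $\mathbf C^{n+1}\setminus0$ by
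$$(z,w)\mapsto\begin{cases}(x_0,\dots,x_{n-1},\ z^2+w)&\text{if }2a_{n-1}\le a_n,\\ (x_0,\dots,x_{n-2},\ z,\ w)&\text{if }2a_{n-1}>a_n.\end{cases}$$
A vertical line $z={\rm const}$ has $\delta=1/a_n$. A general line has $\delta=2/a_n$ in the first case and $\delta=1/a_{n-1}$ in the second. By (2.2), $h^{2,0}\le1$ on vertical lines and $h^{2,0}\le2$ on general lines.

(a) *A second variation of K3 type.*

The invariants of $V$ along the lines parallel to the last coordinate axis form a proper local subsystem, so they vanish. Hence $H^1(\Pi^0,V)$ injects into the cohomology of a vertical line, and
$$W_2H^1(\Pi^0,V)\ \text{ has }\ h^{2,0}=1.\tag{4.1}$$
So $H$ lies in the cohomology of one simple summand $V'$ of $V|_\Pi$. It is absolutely irreducible by Lemma 5. Let $D\subset\Pi$ be the curve around which it has nontrivial monodromy. As in (1.2), write
$$H^1(L,V')=IH^1(\mathbf P^2,V')\oplus\mathcal K_L .$$

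Let $L_y$ be the line of slope $y$ through a general point of $\Pi$. As $y\to\infty$ it tends to a vertical line, which has smaller degree in $B$. So the semistable limit has a second component which is not contracted in $B$. By Lemmas 2 and 4, $\lim H^1(L_y,V')$ contains $H$ twice as a subquotient. By (4.1), the constant summand contains it only once. Therefore
$$h^{2,0}(\mathcal K)=1,\qquad{\rm rk}\,\mathcal K\ge b .$$
The restriction of $\mathcal K$ to the pencil $(L_y)$ is absolutely irreducible.

(b) *Proposition 3 applies with $d=3$.*

Let $\gamma(z)$ parametrize the image of $L_y$. Equality holds in (2.2), so the section $\partial_{x_n}dz$ is $L^2$. Its projection $\eta$ to $\mathcal K^{2,0}$ has the form $(\partial_{x_n}-\beta\gamma')dz$, with $\beta$ independent of $z$. Whatever $\beta$ is, the Euclidean $L^2$ norm of this vector over $|z|<1$ is at least $c(1+|y|)^{-1}$.

By Lemma 6 (1) and homogeneity, the forms $a_0x_0\,dx_i-a_ix_i\,dx_0$ have Hodge norm $O((1+|y|)^2)$ on this part of the line. Hence $\|\eta\|\ge c'(1+|y|)^{-3}$. We obtain numbers $m_q$ with $\sum m_q\le6$.

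(c) At a line of the pencil tangent to $D$, the monodromy of $\mathcal K$ has support $1$ or $2$. By Proposition 3 (1), the number of these lines is bounded. So the nonlinear part of $D$ has bounded class. By biduality it has bounded degree.

(d) **Claim.** *Let $L_q$ pass through a singular point $o$ of $D$. Then the support of the monodromy $T$ at $q$ is at most a bounded multiple of $m_q$.*

Call a branch of $D$ at $o$ *free* if it is a line, is not tangent to another branch, and has unipotent monodromy. The plane is transversal to the strata of the discriminant. So, by (c) and Lemma 6 (3), the other branches have bounded total multiplicity.

A nearby line meets a small ball around $o$ in a disc. Join each point of $D$ in this disc to the boundary by an arc, and give the arc a vanishing cycle $\delta$ as coefficient. The image of $T-1$ lies in the span of the variations of these relative cycles. The branches which are not free contribute a space of bounded dimension.

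Outside small discs around the non-free points, the geometric monodromy is one full turn relative to the boundary. So for a free branch the variation is represented by a loop $\nu(\delta)$. This loop runs out along the arc, once around the boundary, and back. The boundary monodromy commutes with the transvection of the branch, so $\delta$ returns as $\pm\delta$.

If the sign is $+$, then $\nu(\delta)$ is the boundary circle with an invariant coefficient. Such classes span an isotropic subspace of $H^1(L_y,V')$, which has dimension at most $4$.

If the sign is $-$, then $T\nu(\delta)=-\nu(\delta)$, so $\nu(\delta)\in\mathcal K$. We shall check that it satisfies the hypotheses of Proposition 3 (2).

Fix a lattice in $V'$. Let $\Lambda$ consist of the classes in $\mathcal K$ of compact cycles on $L_y^0$ with coefficients in this lattice. Write the transvection as $1+\langle\cdot,\delta^*\rangle\delta$, where $\delta^*$ is primitive in the dual lattice and proportional to $\delta$.

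Choose a lattice vector $u$ with $\langle u,\delta^*\rangle=1$. Close up $\nu(\delta)$ by a small circle around its endpoint, with coefficient $\pm2u$. This shows that $\nu(\delta)\in\Lambda$. The locally finite cycle $\nu(\delta^*)$ lies in $\Lambda^*$. In their intersection only the small circle contributes, since $\langle\delta,\delta^*\rangle=0$. Thus
$$Q(\nu(\delta),\nu(\delta^*))=\pm4 .$$

Put $\epsilon=|y-q|$. The compact cycle can be taken of length $O(\epsilon)$, at distance comparable to $\epsilon$ from $D$. Vertical lines have bounded area, so $\|\partial_{x_n}\|=O(1/\epsilon)$ on the cycle. The flat coefficients grow at most like a power of $\log(1/\epsilon)$. The period $Q(\nu(\delta),\eta)$ therefore has at most such growth. It is holomorphic and changes sign around $q$, so it is $O(\epsilon^{1/2})$.

Proposition 3 (2) now shows that the support of $T$ is at most $2e^{4\pi}m_q+r_0$, with $r_0$ bounded. This proves the Claim when the support exceeds $2r_0$. For smaller support we use Proposition 3 (1).

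(e) Finally take a general pencil of *parallel* lines. The invariants of $\mathcal K$ along such pencils form a local subsystem of $\mathcal K$. Invariant classes lift to $W_2H^1(\Pi^0,V')$. So this subsystem is proper by (4.1), and hence zero.

Consequently ${\rm rk}\,\mathcal K$ is at most the sum of the supports of the local monodromies at the finite members of this pencil. The singular members are the tangents to $D$ and the lines through singular points of $D$. Their monodromies are conjugate to those in (c) and (d). So the sum is bounded, and so is $b\le{\rm rk}\,\mathcal K$. Q.E.D.

Propositions 10 and 11 give the following, the case of surfaces being clear.

**Theorem 12.** *Let $X$ be a projective irreducible symplectic variety with a Lagrangian fibration. If $H^2(X,\mathbf Q)^{\rm tr}$ has only scalar Hodge endomorphisms, then its dimension is bounded by an absolute constant.*

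**Theorem 13.** *There is an absolute constant $b_*$ such that $b_2(X)\le b_*$ for every primitive symplectic variety $X$.*

*Proof.* We may assume that $b_2(X)\ge7$. By [BL], $X$ has a projective locally trivial deformation. Passing to a $\mathbf Q$-factorial terminalization does not decrease $b_2$. So we may assume that $X$ is projective, $\mathbf Q$-factorial and terminal. Let $q$ be its integral Beauville–Bogomolov form.

By [LMP], the primitive wall divisors in this deformation class have squares bounded below. So there is a prime $N$ with the following property. On every projective locally trivial deformation, the nef cone is cut out of the closed positive cone by integral classes of square in $(-N,0)$.

Let $\ell$ be a primitive isotropic class. By Meyer's theorem it extends to a basis $\ell,\ell'$ of a primitive isotropic plane. Take an integral class $m$ with $q(\ell,m)\ne0$. On the saturation of $\langle\ell,\ell'+Nm\rangle$, the form $q$ has signature $(1,1)$ and is divisible by $N$. These planes are dense among the real planes of signature $(1,1)$.

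By the Local Torelli Theorem, we may deform $X$ to a very general period orthogonal to one such plane. Then $X$ is projective [BL], and the plane is its rational Néron–Severi space. The Hodge structure $H=H^2(X,\mathbf Q)^{\rm tr}$ has dimension $b_2-2$ and only scalar endomorphisms. There are no walls, so $\ell$ or $-\ell$ is nef.

Generalized abundance [OA] says in particular that a nef divisor on a projective klt variety with trivial canonical class is numerically semiample. Since $q(\ell)=0$, we obtain a nontrivial fibration. It is Lagrangian by [Sc].

By the decomposition theorem [HP], a quasi-étale cover of $X$ is a product of an abelian variety and irreducible symplectic varieties. Suppose that there is no factor of the second kind. Then $X$ is the quotient of a torus by a finite group whose tangent representation has exactly one invariant 2-form up to scalars. Such a representation has an endomorphism algebra of dimension at most $4$, so $b_2\le6$. This was excluded.

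So there is an irreducible factor $X_1$. The pulled back fibration is a product, and induces a Lagrangian fibration on $X_1$. Restriction identifies $H$ with $H^2(X_1,\mathbf Q)^{\rm tr}$. Theorem 12 now bounds $b_2(X)-2$. Q.E.D.

*Proof of Corollary 14.* Only the statement on singularities needs proof. After a locally trivial deformation, $X$ is projective. Consider a component of the singular locus of codimension two, with transversal Milnor number $\mu$. A $\mathbf Q$-factorial terminalization has at least $\mu/2$ exceptional divisors over it. The classes of all these divisors are independent in $H^2$, and Theorem 13 applies to the terminalization. Q.E.D.

**Remark.** Theorem 13 does not bound the number of deformation types in a given dimension. The argument gives no information when $b_2=3$ or $4$, where there need be no isotropic class.
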